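\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=3pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Rep}{\operatorname{Rep}}\newcommand{\GL}{\operatorname{GL}}
\title[Spherical objects on Milnor fibers]{Spherical objects on Milnor fibers.\\
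Number fields and the Lagrangian realization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that a spherical object in the Fukaya category of a Milnor fiber
need not be represented by a Lagrangian submanifold. For every isolated
hypersurface singularity of dimension at least three and multiplicity at
least $14$ we construct a spherical twisted complex of Lagrangian spheres
which is not isomorphic to a closed exact Lagrangian with a local system of
any finite rank. No nonzero power of its twist functor comes from a
symplectomorphism. The obstruction is the field of moduli of the object.
Once the multiplicity exceeds a universal constant, every number field
occurs as the field of moduli of a spherical object on one and the same
Milnor fiber.
\end{abstract}
\maketitle\tableofcontents

\section{Introduction}
Let $h:(\CC^{n+1},0)\to(\CC,0)$ be an isolated hypersurface singularity of
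dimension $n\ge2$ and $M$ its Milnor fiber. A Lagrangian sphere in $M$ is a
spherical object of the Fukaya category, and its Dehn twist acts as the
twist functor of Seidel and Thomas \cite{ST,SeidelBook}. The realization
problem asks for a converse. Is every spherical object represented by a
Lagrangian, possibly carrying a local system? Is every autoequivalence
induced by a symplectomorphism, at least after passing to a power?

The known classifications point to a positive answer. Ishii, Ueda and Uehara
\cite{IU,IUU} treat type $A$ for $n=2$, and Bapat, Deopurkar and Licata
\cite{BDL} treat the two-dimensional Calabi--Yau categories of all types
$ADE$. Every spherical object there is obtained from a vanishing cycle by
twists and shifts. For type $A_2$ in higher dimension see Abouzaid and Smith
\cite{AbS}. In type $A$ with $n\ge3$ the autoequivalence group is generated
by Dehn twists and the shift; Keating, Smith and Wemyss \cite[\S3]{KSW}
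use this to split the symplectic monodromy. Outside singularity theory there
are realization theorems for real surfaces \cite{HKK,AuS} and for the
conifold smoothing \cite{KS}. To our knowledge both questions have remained
open for general singularities. We answer both in the negative in every
dimension $n\ge3$.

Take the equation $t^3+t+1=0$. It is the closing condition for a
configuration of eleven points and twelve lines in the projective plane,
with $38$ incidences. The linear symmetries, the parameters and the
incidences form a three-term complex of Euler characteristic
\[
                 9-46+38=1 .
\]
At each root the incidences are transverse, so the only cohomology is the
line of scalars. We turn the three resulting configurations into three
spherical objects, which the automorphisms of $\CC$ permute as they permute
the roots. A Lagrangian representative would force these roots into a
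cyclotomic field, whereas their Galois group is $\mathfrak S_3$.

\subsection{Which objects count as geometric?}
A \emph{brane} is a closed embedded exact Lagrangian $L\subset M$ with a
grading, a spin structure and a complex local system $\rho$ of finite rank.
The branes form the Fukaya category $\cF(M)$. We write $\cD(M)$ for the
homotopy category of its twisted complexes. An object $E\in\cD(M)$ is
\emph{geometric} if it is isomorphic to a brane, and \emph{spherical} if
\[
       \Hom^*(E,E)\simeq\CC\oplus\CC[-n].
\]
Put $\chi(Y,E)=\sum_i(-1)^i\dim\Hom^i(Y,E)$. We call $E$ \emph{primitive}
if $\chi(Y,E)=1$ for some $Y\in\cD(M)$.

\begin{theorem}[Failure of realization]\label{thm:main}
Let $M$ be the Milnor fiber of an isolated hypersurface singularity of
dimension $n\ge3$ and multiplicity at least $14$. There is a primitive
spherical twisted complex $E$ of Lagrangian spheres in $M$ with the
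following properties.
\begin{enumerate}
\item The object $E$ is not geometric.
\item There is a Lagrangian sphere $S$ such that $T_E^kS$ is not geometric
for any $k\ne0$. Here $T_E$ is the twist functor of $E$.
\item No nonzero power of $T_E$ lies in the group generated by shifts,
compactly supported symplectomorphisms and twists along spherical branes of
rank one.
\end{enumerate}
In particular the autoequivalences induced by graded symplectomorphisms
have infinite index in the autoequivalence group of $\cD(M)$.
\end{theorem}

The theorem concerns embedded exact branes. It does not exclude
representatives which are immersed and carry a bounding cochain in the
sense of \cite{AJ}, since the coefficients of a cochain are not confined to
a cyclotomic field. Our proof uses $n\ge3$ and leaves the case $n=2$ open.

\subsection{The field of moduli and its possible values}
The structure maps of $\cF(M)$ count polygons with integer signs. An
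automorphism $\sigma$ of the field $\CC$ therefore sends an object $E$ to a
conjugate object $E^\sigma$. The \emph{field of moduli} of $E$ is the fixed
field of
\[
       \{\sigma\in\Aut(\CC):E^\sigma\simeq E\}.
\]
It is $\QQ$ for a Lagrangian sphere. For a primitive spherical brane it is
an abelian extension of $\QQ$ (Proposition~\ref{prop:cyclotomic}). For
twisted complexes, all number fields occur on a single manifold.

\begin{theorem}[All number fields on one Milnor fiber]\label{thm:universal}
There is an integer $d_0$ with the following property. Let $M$ be the
Milnor fiber of an isolated hypersurface singularity of dimension $n\ge3$
and multiplicity at least $d_0$. To every $\theta\in\overline\QQ$ one can
assign a primitive spherical twisted complex $E_\theta$ of Lagrangian
spheres in $M$ so that, for all $\sigma\in\Aut(\CC)$,
\begin{equation}\label{eq:family}
 E_\theta^\sigma\simeq E_{\sigma(\theta)},\qquad
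 \Hom^{\le0}(E_\theta,E_{\theta'})=0\quad(\theta\ne\theta').
\end{equation}
The field of moduli of $E_\theta$ is $\QQ(\theta)$. Whenever this is not an
abelian extension of $\QQ$, the object $E_\theta$ has properties
\textup{(1)--(3)} of Theorem~\ref{thm:main}.
\end{theorem}

Thus $\operatorname{Gal}(\overline\QQ/\QQ)$ acts faithfully on a set of
spherical objects of $M$, although it fixes every Lagrangian sphere. The
constant $d_0$ is effective and does not depend on $n$.

\subsection{From a polynomial to a twisted complex}
The construction has three stages,
\[
 \text{matrix equations}\ \longrightarrow\
 \text{configurations of subspaces}\ \longrightarrow\ \cD(M).
\]
Encoding arithmetic by incidences goes back to von Staudt, and for matrices
to von Neumann \cite{vN}. It underlies the universality theorems of Mn\"ev
\cite{Mnev} and Vakil \cite{Vakil}. Here we must also keep the equations
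transverse, because each dependence among them would contribute to
$\Ext^2$. The passage to $\cD(M)$ rests on the computation of the directed
Fukaya category of a Fermat polynomial by Futaki and Ueda \cite{FU}, and on
Seidel's description of its image in the Fukaya category of the fiber
\cite{SeidelHH,SeidelI}.

Two further precedents should be mentioned. Walcher \cite{Walcher} found
nonabelian number fields attached to curves on the mirror quintic and asked
for their meaning on the symplectic side. Exotic orbits of exceptional
collections, and of stability conditions, were found by Chang, Haiden and
Schroll \cite{CHS} and by Nordskova \cite{Nordskova}. The device of
separating orbits by a symmetry which fixes all standard objects belongs to
that circle of ideas.

\subsection{Main results and plan of the paper}
Section~\ref{sec:conjugation} contains the obstruction. It bounds the field
of moduli of a primitive spherical brane and follows this field through the
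powers of a twist. Proposition~\ref{prop:criterion} reduces both theorems
to the construction of objects satisfying \eqref{eq:family}.

Section~\ref{sec:configurations} attaches an object of $\cD(M)$ to a
configuration of subspaces. The multiplicity required in
Theorem~\ref{thm:transfer} depends on the incidence graph, but not on the
dimensions of the subspaces. Section~\ref{sec:matrices} replaces any finite
system of matrix equations by one such graph.
Section~\ref{sec:universal} gives seven equations which, as the size of the
matrices grows, produce every algebraic number. This proves
Theorem~\ref{thm:universal}. The plane configuration in
Section~\ref{sec:plane} gives the explicit bound of
Theorem~\ref{thm:main}.

\section{Conjugation of branes and of their twists}\label{sec:conjugation}
The Milnor fiber is a simply connected Liouville domain with vanishing
first Chern class. Its Fukaya category is $\ZZ$-graded and requires no
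Novikov parameter.

\subsection{The Fukaya category and its coefficients}
We use the following standard properties \cite[Chapter~II]{SeidelBook}. For
the third, see also \cite{Ganatra}.
\begin{enumerate}[label=(F\arabic*)]
\item The Floer complex of $(L,\rho)$ and $(L',\rho')$ is a finite sum of
spaces $\Hom(\rho_x,\rho'_{x'})$, each placed in one degree. The structure
maps are sums of compositions of parallel transports, with integer
coefficients.
\item The endomorphisms of a brane $(L,\rho)$ are $H^*(L;\End\rho)$.
\item Poincar\'e duality lifts to a quasi-isomorphism of bimodules
$\cF(M)\simeq\cF(M)^\vee[-n]$. In particular
$\Hom^i(Y,Z)\simeq\Hom^{n-i}(Z,Y)^\vee$ in $\cD(M)$.
\item A deformation of Liouville domains induces a quasi-equivalence. The
inclusion of a Liouville subdomain induces a cohomologically full and
faithful functor.
\end{enumerate}
Choose the perturbation data independently of the local systems. By (F1),
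the assignment $\rho\mapsto\rho^\sigma=\CC\otimes_{\sigma}\rho$ defines a
$\sigma$-semilinear automorphism of $\cF(M)$. It extends to twisted
complexes, and this defines $E^\sigma$. The functors in (F4), and those
induced by compactly supported symplectomorphisms, also come from integer
counts. They commute with conjugation.

\begin{proposition}\label{prop:cyclotomic}
A primitive brane has rank one. A spherical brane of rank one is fixed by
every automorphism of $\CC$ which fixes the roots of unity.
\end{proposition}
\begin{proof}
Let $\rho$ have rank $r$. By (F1) the complex computing
$\Hom^*(Y,(L,\rho))$ has dimension divisible by $r$ in each degree, for
every twisted complex $Y$. Primitivity gives $r=1$.

If $(L,\rho)$ is spherical of rank one, (F2) gives
$H^*(L;\CC)\simeq H^*(S^n;\CC)$. Hence $L$ is connected and $H_1(L;\ZZ)$ is
finite. The holonomies of $\rho$ are roots of unity, so
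$\rho^\sigma\simeq\rho$ whenever $\sigma$ fixes them.
\end{proof}

\subsection{The powers of a twist}
For a spherical object $E$ the twist is defined by the triangle
\[
   \Hom^*(E,Y)\otimes E\longrightarrow Y\longrightarrow T_EY .
\]
By (F3) and \cite{ST} it is an autoequivalence, with $T_EE\simeq E[1-n]$.
The triangle shows that $(T_EY)^\sigma\simeq T_{E^\sigma}Y^\sigma$.

\begin{lemma}\label{lem:twist}
Let $E$ be spherical, $\sigma\in\Aut(\CC)$ and $E'=E^\sigma$. Suppose
\[
   \Hom^{\le0}(E,E')=\Hom^{\le0}(E',E)=0 .
\]
Let $S\simeq S^\sigma$ be an object with $\Hom^*(E,S)\ne0$. Then
$(T_E^kS)^\sigma\not\simeq T_E^kS$ for all $k\ne0$.
\end{lemma}
\begin{proof}
We have $(T_E^kS)^\sigma\simeq T_{E'}^kS$. Fix $k>0$; we treat the
exponents $k$ and $-k$ in turn. Suppose $\Hom^i(E',Y)=0$ for $i<l$. The
cone of $Y\to T_{E'}Y$ is a sum of objects $E'[m]$ with $m\le1-l$. Apply
the powers of $T_{E'}$ to this map and compose. Since $T_{E'}$ lowers the
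shift of $E'$, we obtain a triangle
\begin{equation}\label{eq:twisttriangle}
       Y\longrightarrow T_{E'}^kY\longrightarrow Z,
\end{equation}
where $Z$ is an iterated extension of objects $E'[m]$ with $m\le1-l$.

\emph{Positive powers.}
Let $l$ be the lowest degree of $\Hom^*(E,S)$. By conjugation it is also
the lowest degree of $\Hom^*(E',S)$. Take $Y=S$ in
\eqref{eq:twisttriangle}. The hypothesis gives $\Hom^{l-1}(E,Z)=0$, and
therefore $\Hom^l(E,T_{E'}^kS)\ne0$. On the other hand
\[
    \Hom^l(E,T_E^kS)=\Hom^{l-k(n-1)}(E,S)=0 .
\]

\emph{Negative powers.}
By (F3), $\Hom^*(S,E)\ne0$. Let $l'$ be its lowest degree, which is also
that of $\Hom^*(S,E')$. Take $Y=E$ and $l=1$ in \eqref{eq:twisttriangle}.
Then $\Hom^{l'-1}(S,Z)=0$, so
\begin{align*}
 \Hom^{l'}(T_{E'}^{-k}S,E)&=\Hom^{l'}(S,T_{E'}^kE)\ne0,\\
 \Hom^{l'}(T_E^{-k}S,E)&=\Hom^{l'-k(n-1)}(S,E)=0 .\qedhere
\end{align*}
\end{proof}

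\begin{proposition}\label{prop:criterion}
Let $\Theta\subset\overline\QQ$ be stable under conjugation. Suppose that
$E_\theta$, $\theta\in\Theta$, are primitive spherical objects which
satisfy \eqref{eq:family} and are twisted complexes of primitive Lagrangian
spheres. Then the field of moduli of $E_\theta$ is $\QQ(\theta)$. If this
field is not abelian over $\QQ$, all assertions of Theorem~\ref{thm:main}
hold with $E=E_\theta$.
\end{proposition}
\begin{proof}
By \eqref{eq:family}, $E_\theta^\sigma\simeq E_\theta$ if and only if
$\sigma(\theta)=\theta$. This gives the first statement. Suppose
$\QQ(\theta)$ is not abelian. It lies in no cyclotomic field, so some
$\sigma\in\Aut(\CC)$ fixes all roots of unity and moves $\theta$. By
Proposition~\ref{prop:cyclotomic} this $\sigma$ fixes every primitive
spherical brane. It moves $E=E_\theta$, which proves (1).

Since $E\ne0$, one of the spheres $S$ from which $E$ is built satisfies
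$\Hom^*(E,S)\ne0$. The objects $T_E^kS$ are primitive and spherical,
because $S$ is. Lemma~\ref{lem:twist} shows that $\sigma$ moves them for
$k\ne0$. This proves (2).

Each generator $\Phi$ listed in (3) satisfies
$\Phi(Y)^\sigma\simeq\Phi(Y^\sigma)$ for all $Y$. For the twists this
follows from Proposition~\ref{prop:cyclotomic}. The property passes to
inverses and products, so the orbit of $S$ under the group in (3) consists
of objects fixed by $\sigma$. It contains no $T_E^kS$ with $k\ne0$.

Finally any symplectomorphism takes $S$ to a Lagrangian sphere. By (2) the
powers of $T_E$ lie in distinct cosets of the subgroup induced by graded
symplectomorphisms.
\end{proof}

\section{Configurations of subspaces and vanishing cycles}
\label{sec:configurations}
The vanishing cycles of a Fermat singularity correspond to the simple
representations of a box in $\ZZ^{n+1}$. Four of its coordinates leave
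enough room for an arbitrary incidence graph.

\subsection{The tangent complex of a configuration}
Let $\Gamma$ be a finite directed graph without loops or multiple arrows.
A \emph{configuration} $X$ of type $\Gamma$ is a finite-dimensional complex
vector space $V$ with a subspace $X_x$ for each vertex $x$, such that
$X_x\subset X_y$ for each arrow $x\to y$. For two configurations let
$C(X,X')$ be the complex
\begin{equation}\label{eq:complex}
 \Hom(V,V')\xrightarrow{\ d^0\ }\bigoplus_x\Hom(X_x,V'/X'_x)
 \xrightarrow{\ d^1\ }\bigoplus_{x\to y}\Hom(X_x,V'/X'_y)
\end{equation}
in degrees $0,1,2$. The map $d^0$ is restriction followed by projection,
and
\[
     (d^1\psi)_{x\to y}=\psi_y|_{X_x}-(\psi_x\bmod X'_y).
\]
Thus $H^0C(X,X')$ is the space of morphisms of configurations.

For $X'=X$ the middle term is the tangent space to a product of
Grassmannians, and $d^0$ is the infinitesimal action of $\GL(V)$. The
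incidences say that the maps $X_x\to V/X_y$ vanish, and $d^1$ is their
derivative up to sign. We call $X$ \emph{isostatic} if $H^*C(X,X)$ is $\CC$
in degree zero.

The graph is \emph{bipartite} if its vertices are divided into sources and
sinks, with all arrows going from a source to a sink.

\begin{lemma}\label{lem:double}
Let $\Gamma^\pm$ be the bipartite graph with a source $x^-$, a sink $x^+$
and an arrow $x^-\to x^+$ for each vertex $x$ of $\Gamma$, and with an
arrow $x^-\to y^+$ for each arrow $x\to y$. Placing $X_x$ at both $x^-$ and
$x^+$ does not change the cohomology of \eqref{eq:complex}.
\end{lemma}
\begin{proof}
The complex for $\Gamma$ is the subcomplex on which
$\psi_{x^-}=\psi_{x^+}$ and the components at the arrows $x^-\to x^+$
vanish. In the quotient, the differences $\psi_{x^+}-\psi_{x^-}$ map
isomorphically to those components.
\end{proof}

Now let $\Gamma$ be bipartite, with sources $p_1,\dots,p_a$ and sinks
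$q_1,\dots,q_b$. Define a poset $\Pi$ as follows. Its minimal elements are
the vertices of $\Gamma$. Each arrow $e:p_i\to q_j$ is an element lying
above $p_i$ and $q_j$. There is also a greatest element $\top$, and there
are no other relations. A representation of a poset is a covariant functor
to finite-dimensional vector spaces. A configuration defines a
representation $\widehat X$ of $\Pi$ by
\[
 p_i\mapsto X_{p_i},\qquad q_j\mapsto X_{q_j},\qquad
 e\mapsto X_{q_j},\qquad \top\mapsto V,
\]
with the inclusions as structure maps.

\begin{lemma}\label{lem:poset}
One has $\Ext^*_\Pi(\widehat X,\widehat X')\simeq H^*C(X,X')$.
\end{lemma}
\begin{proof}
The constant representation $I$ with value $V'$ is injective, because
$\Hom(Y,I)=\Hom(Y_\top,V')$. It contains $\widehat X'$, and the quotient
$W$ vanishes at $\top$. Put $\Pi^\circ=\Pi\setminus\{\top\}$. Extension by
zero takes injective representations of $\Pi^\circ$ to injective
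representations of $\Pi$. Hence $\Ext^*(\widehat X,W)$ can be computed on
$\Pi^\circ$. This poset is a quiver without relations, so the computation
is given by
\[
 \bigoplus_{y\in\Pi^\circ}\Hom(\widehat X_y,W_y)\longrightarrow
 \bigoplus_{y<z\text{ in }\Pi^\circ}\Hom(\widehat X_y,W_z).
\]
For each $e:p_i\to q_j$ the summand at $e$ maps isomorphically to the
summand at $q_j<e$. As in Lemma~\ref{lem:double}, we may pass to the
subcomplex with $\psi_e=\psi_{q_j}$. It consists of the last two terms of
\eqref{eq:complex}. The sequence $0\to\widehat X'\to I\to W\to0$ supplies
the first term and the map $d^0$.
\end{proof}

\subsection{The Fermat singularity and its box}
Fix $d\ge3$ and put
\[
  f=z_0^d+\dots+z_n^d,\qquad \Lambda=\{0,\dots,d-2\}^{n+1},
\]
with the product order on $\Lambda$. Write $D^b(\Lambda)$ for the bounded
derived category of its complex representations. Let $S_x$ and $P_x$ be
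the simple and the projective representation at $x$. Then
$\Hom(P_x,P_y)=\CC$ if $y\le x$, and this group is zero otherwise.

Futaki and Ueda \cite[Theorem~1.1]{FU} identify the directed Fukaya
category of $f$ with the $(n+1)$st tensor power of the directed category of
type $A_{d-1}$. The latter has $d-1$ objects, with one morphism of degree
one between neighbors. In other words, for a suitable distinguished basis
of vanishing cycles the derived directed category is $D^b(\Lambda)$, and
the graded vanishing cycles correspond to the $S_x$.

\begin{proposition}\label{prop:fermat}
Let $M_f$ be the Milnor fiber of $f$. There is an exact functor
$\Psi:D^b(\Lambda)\to\cD(M_f)$ which takes the $S_x$ to vanishing cycles
and commutes with conjugation. For all $Y,Z$ there is a long exact sequence
\begin{equation}\label{eq:seidel}
\begin{split}
 \cdots&\to\Ext^i(Y,Z)\to\Hom^i(\Psi Y,\Psi Z)\\
 &\to\Ext^{n-i}(Z,Y)^\vee\to\Ext^{i+1}(Y,Z)\to\cdots .
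\end{split}
\end{equation}
\end{proposition}
\begin{proof}
Let $\cB_\QQ$ be a strictly unital model, over $\QQ$, for the full
subcategory on the distinguished basis. Let $\cA_\QQ\subset\cB_\QQ$ be the
directed subcategory, and write $\cA\subset\cB$ for their
complexifications. The functor $\Psi$ is induced by this inclusion.

\emph{Rational coefficients.}
The vanishing cycles form a full exceptional collection in $D^b\cA_\QQ$.
The dual collection consists of objects $P_x^\QQ$ with
$\Hom^*(P_x^\QQ,S_y)=\delta_{xy}\QQ$. Their complexifications are the
$P_x$. Consequently $\Hom^*(P_x^\QQ,P_y^\QQ)$ is $\QQ$ in degree zero for
$y\le x$, it vanishes otherwise, and the compositions of nonzero morphisms
are nonzero. Let $m$ be the greatest element of $\Lambda$ and choose
nonzero maps $\iota_x:P_m^\QQ\to P_x^\QQ$. For $y\le x$ there is a unique
map $P_x^\QQ\to P_y^\QQ$ taking $\iota_x$ to $\iota_y$. These maps are
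closed under composition. They identify the endomorphism algebra of
$\bigoplus_xP_x^\QQ$ with the incidence algebra of $\Lambda$ over $\QQ$.
It lies in degree zero, so there are no higher products. We may therefore
take $\Psi$ to be the complexification of an $A_\infty$ functor over $\QQ$.
It then commutes with $\Aut(\CC)$.

\emph{The exact sequence.}
This is Seidel's identification $\cB/\cA\simeq\cA^\vee[-n]$ of
$\cA$-bimodules \cite{SeidelHH,SeidelI}. We recall the reason. By (F3)
there is a map $\cB\to\cB^\vee[-n]\to\cA^\vee[-n]$. Its restriction to
$\cA$ is a functional of nonzero degree on the Hochschild homology of
$\cA$. That homology is concentrated in degree zero, since $\cA$ is
directed. The map therefore factors through $\cB/\cA$. On each pair of
vanishing cycles the resulting map is a quasi-isomorphism by Poincar\'e
duality. Evaluating $0\to\cA\to\cB\to\cB/\cA\to0$ on a pair of twisted
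complexes gives \eqref{eq:seidel}.
\end{proof}

\subsection{Singularities of large multiplicity}
The next lemma is a case of the embedding of Milnor fibers under adjacency;
compare \cite{Keating}.

\begin{lemma}\label{lem:adjacent}
If $h$ has multiplicity at least $d$, a Liouville deformation of its Milnor
fiber contains a Liouville subdomain deformation equivalent to $M_f$.
\end{lemma}
\begin{proof}
Let $h_d$ be the homogeneous part of degree $d$ of $h$, possibly zero. For
all but finitely many $\epsilon$ the form $G=h_d+\epsilon f$ defines a
smooth projective hypersurface. Take such an $\epsilon$ small and put
$h'=h+\epsilon f$. Fix a Milnor ball for $h$. For small $(\epsilon,\delta)$
the hypersurfaces $h+\epsilon f=\delta$ are transverse to its boundary, and
the smooth ones are parametrized by a connected set. So for small $r>0$ the
part of $\{h'=r^d\}$ in this ball is a deformation of the Milnor fiber.

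Join $G$ to $f$ by a path of forms defining smooth projective
hypersurfaces. Choose $R$ so large that the level sets at $1$ of all these
forms are transverse to every sphere of radius at least $R$. After
rescaling by $1/r$, the part of $\{h'=r^d\}$ with $|z|\le Rr$ becomes
\[
       \{z:\ r^{-d}h'(rz)=1,\ |z|\le R\}.
\]
As $r\to0$ it converges smoothly to $\{G=1,\ |z|\le R\}$. The chosen path
deforms this domain to a rescaled Milnor fiber of $f$.
\end{proof}

\begin{theorem}\label{thm:transfer}
Let $\Gamma$ be bipartite with $a\ge3$ sources and $b\ge3$ sinks, and mark
one source. Let $M$ be the Milnor fiber of a singularity of dimension
$n\ge3$ and multiplicity at least $\max(a,b)+2$. To every configuration $X$
of type $\Gamma$ one can assign a twisted complex $E(X)$ of primitive
Lagrangian spheres in $M$ so that the following hold.
\begin{enumerate}
\item $E(X)^\sigma\simeq E(X^\sigma)$ for all $\sigma\in\Aut(\CC)$.
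\item $\Hom^i(E(X),E(X'))\simeq H^iC(X,X')$ for $i\le0$.
\item If $X$ is isostatic, then $E(X)$ is spherical.
\item If the subspace at the marked source has dimension one, then $E(X)$
is primitive.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $d=\max(a,b)+2$. By Lemma~\ref{lem:adjacent} and (F4) it suffices to
treat $M=M_f$. Number the sources so that $p_3$ is the marked one.

\emph{The poset inside the box.}
Using the first four coordinates of $\Lambda$ and setting the others to
zero, put
\[
 p_i=(i,a+1-i,0,0),\qquad q_j=(0,0,j,b+1-j),\qquad \top=(a,a,b,b).
\]
Send an arrow $p_i\to q_j$ to $p_i+q_j$. The pairs $(i,a+1-i)$ are mutually
incomparable, as are the pairs $(j,b+1-j)$. Hence the order induced from
$\Lambda$ is exactly that of $\Pi$. Both categories of representations have
finite global dimension, so sending $P_y$ to $P_y$ defines a full and
faithful functor $\iota:D^b(\Pi)\to D^b(\Lambda)$. It is defined over
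$\QQ$. Set
\[
             E(X)=\Psi(\iota\widehat X).
\]
This is a twisted complex of vanishing cycles, and (1) holds. If $x,y$ are
neighbors in $\Lambda$, then $\Ext^*(S_x,S_y)$ is one-dimensional for one
ordering of the pair and zero for the other. By \eqref{eq:seidel} the
corresponding vanishing cycles have Euler pairing $\pm1$. Thus every
vanishing cycle in the basis is primitive.

\emph{Morphisms.}
By Lemma~\ref{lem:poset} the groups $\Ext^*(\iota\widehat X',\iota\widehat X)$
lie in degrees $0,1,2$. Since $n\ge3$, the dual term in \eqref{eq:seidel}
vanishes for $i\le0$. This gives (2). If $X=X'$ is isostatic, the two outer
terms of \eqref{eq:seidel} contribute one copy of $\CC$ each, in degrees
$0$ and $n$. This gives (3).

\emph{An Euler pairing equal to one.}
Write $[\widehat X]=\sum_{y\in\Pi}m_y[P_y]$ in the Grothendieck group.
Since $p_3$ is minimal, $m_{p_3}=\dim X_{p_3}$. For $z\in\Lambda$,
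\eqref{eq:seidel} gives
\[
  \chi(\Psi P_z,E(X))=\sum_{y\le z}m_y+(-1)^n\sum_{y\ge z}m_y .
\]
Take $z_k=(k,a,0,0)$ for $k=2,3$. The elements of $\Pi$ below $z_k$ are
$p_1,\dots,p_k$, and the only one above it is $\top$. Therefore
\[
     \chi\bigl(\Psi P_{z_3}\oplus\Psi P_{z_2}[1],E(X)\bigr)=\dim X_{p_3},
\]
which proves (4).
\end{proof}

\section{Matrix equations as incidence conditions}\label{sec:matrices}
Let $Q$ be a finite quiver. A \emph{relation} from a vertex $i$ to a vertex
$j$ is a nonzero integral linear combination of paths from $i$ to $j$,
where trivial paths are allowed. Fix a finite set $R$ of relations. For
vector spaces $U_i$ of dimension vector $\mathbf d$, evaluation of the
relations is a polynomial map
\[
 \mu:\Rep(Q,\mathbf d)=\bigoplus_{c:i\to j}\Hom(U_i,U_j)
   \longrightarrow\bigoplus_{(r:i\to j)\in R}\Hom(U_i,U_j).
\]
A \emph{solution} is a representation $U$ with $\mu(U)=0$. Its tangent
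complex is
\begin{equation}\label{eq:tangent}
 K(U):\quad\bigoplus_i\End(U_i)\longrightarrow\Rep(Q,\mathbf d)
    \xrightarrow{\ d\mu_U\ }\bigoplus_{(r:i\to j)\in R}\Hom(U_i,U_j),
\end{equation}
where the first map is the infinitesimal change of basis. We call $U$
isostatic if $H^*K(U)$ is $\CC$ in degree zero.

\begin{proposition}\label{prop:encode}
There is a graph $\Gamma$, depending only on $(Q,R)$, and a full and
faithful functor $U\mapsto X(U)$ from solutions to configurations of type
$\Gamma$. It commutes with $\Aut(\CC)$ and satisfies
\[
        H^*C(X(U),X(U))\simeq H^*K(U).
\]
For each vertex $i$ of $Q$ there is a vertex of $\Gamma$ at which $X(U)$ is
a copy of $U_i$.
\end{proposition}
\begin{proof}
Put $V=\bigoplus_iU_i^{\oplus3}$. We call the summands $U_{i,\alpha}$,
$\alpha=1,2,3$, the \emph{slots}, and write $x_\alpha$ for the copy of
$x\in U_i$ in $U_{i,\alpha}$. Let $V^{i,\alpha}$ be the sum of all slots
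except $U_{i,\alpha}$. For a linear map $\varphi:U_i\to U_j$ and
$\alpha\ne\beta$ put
\[
     \varphi_{\alpha\beta}=\{x_\alpha-(\varphi x)_\beta:x\in U_i\}.
\]
Let $\overline\varphi_{\alpha\beta}$ be the direct sum of this subspace
with all slots except $U_{i,\alpha}$ and $U_{j,\beta}$. It is the kernel of
the surjection
\begin{equation}\label{eq:quotient}
     V\longrightarrow U_j,\qquad v\longmapsto v_{j,\beta}+\varphi(v_{i,\alpha}).
\end{equation}

\emph{Three kinds of step.}
Start with one vertex for each slot and no arrows. We add new vertices $z$
one at a time. Different vertices may carry the same subspace.
\begin{enumerate}[label=(\alph*)]
\item $X_z$ is the direct sum of some earlier subspaces. Add an arrow from
each summand to $z$.
\item $X_z=X_x\cap X_y$ for earlier vertices with $X_x+X_y=V$. Add the
arrows $z\to x$ and $z\to y$.
\item $X_z$ is a subspace of an earlier $X_y$. Add the arrow $z\to y$.
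\end{enumerate}
Consider the part of $d^1$ from $\Hom(X_z,V/X_z)$ to the summands of the
new arrows. It is bijective in (a). It is bijective in (b), because
$V/X_z\simeq V/X_x\oplus V/X_y$. It is surjective in (c). Thus after any
sequence of steps the incidences are transverse. Moreover, the subspace
added in (a) or (b) is determined by the earlier ones.

We use (c) only for the subspaces $(1_i)_{12}$ and $(1_i)_{23}$, where
$1_i$ is the identity of $U_i$, and for $c_{12}$, where $c$ runs over the
arrows of $Q$. Each is inserted in the sum of its two slots, which is first
formed by (a).

\emph{Products and sums.}
Let $\varphi:U_i\to U_j$ and $\psi:U_j\to U_k$, and let
$\alpha,\beta,\gamma$ be distinct. Then
\begin{equation}\label{eq:product}
 (\psi\varphi)_{\alpha\gamma}
   =(\varphi_{\alpha\beta}\oplus\psi_{\beta\gamma})\cap V^{j,\beta}.
\end{equation}
The intersection is of type (b), since $\psi_{\beta\gamma}$ is
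complementary to $V^{j,\beta}$. This constructs $(1_i)_{13}$, and
$(1_i)_{\beta\alpha}=(1_i)_{\alpha\beta}$. Composing with identities in
\eqref{eq:product} changes either index of $\varphi_{\alpha\beta}$ to the
third one. Hence any one of the six subspaces $\varphi_{\alpha\beta}$
yields the others.

For $\varphi,\psi:U_i\to U_j$ form
\[
 A=(\varphi_{12}\oplus U_{j,3})\cap\overline\psi_{13}
   =\{x_1-(\varphi x)_2-(\psi x)_3:x\in U_i\}.
\]
Then
\[
       (\varphi+\psi)_{12}=(A\oplus(1_j)_{32})\cap V^{j,3}.
\]
Both intersections are of type (b): the slot $U_{j,3}$ is complementary to
$\overline\psi_{13}$, and $(1_j)_{32}$ is complementary to $V^{j,3}$. The
zero map gives $0_{12}=U_{i,1}$. We can therefore construct $\varphi_{12}$
for every sum of paths $\varphi$. The sequence of steps depends only on the
expression for $\varphi$. It is valid for all dimension vectors and all
values of the arrows.

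\emph{Closing the configuration.}
Write each relation from $i$ to $j$ as $\psi-\varphi$, where $\varphi,\psi$
are sums of paths. Construct $\varphi_{12}$ and $\overline\psi_{12}$. Let
$\Gamma_0$ be the graph obtained after doing so for all relations. Define
$\Gamma$ by adding the arrows $\varphi_{12}\to\overline\psi_{12}$. By
\eqref{eq:quotient} the map
\[
    U_i\simeq\varphi_{12}\longrightarrow V/\overline\psi_{12}\simeq U_j
\]
is $\psi-\varphi$. Thus a solution $U$ gives a configuration $X(U)$ of type
$\Gamma$, compatibly with conjugation.

A linear map which preserves the slots and the subspaces
$(1_i)_{12},(1_i)_{23}$ has the form $\bigoplus_i\phi_i^{\oplus3}$. It
preserves $c_{12}$ exactly when the $\phi_i$ commute with $c$. It then
preserves all the sums and intersections. Hence the functor is full and
faithful.

\emph{The two tangent complexes.}
Consider configurations of type $\Gamma_0$ in $V$ with the dimensions of
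$X(U)$. Let $\mathcal C$ be the open subset where the slots form a direct
sum, the subspaces $(1_i)_{12},(1_i)_{23}$ are graphs of isomorphisms, and
the $c_{12}$ are graphs of linear maps. By the preceding steps it is cut
out transversely, and
\[
   \mathcal C\simeq\GL(V)\times^{G}\Rep(Q,\mathbf d),
   \qquad G=\prod_i\GL(U_i).
\]
The remaining incidences form the equivariant section on $\mathcal C$
induced by $\mu$. Therefore $H^2C(X(U),X(U))$ is the cokernel of $d\mu_U$,
and $H^1$ is its kernel modulo the tangent space to the $G$-orbit. Both
groups $H^0$ equal $\End(U)$.
\end{proof}

\section{One system of equations for all number fields}\label{sec:universal}
A fixed graph corresponds to a fixed list of equations, so the coefficients
of a polynomial cannot be written into the relations. We store them in a
diagonal matrix, and let the equations carry out Horner's rule.

\subsection{The seven relations and their solutions}
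Let $Q$ have two vertices $0,1$, with three loops $J,D,B$ at $1$, one loop
$t$ at $0$, three arrows $v,s,u:0\to1$ and one arrow $w:1\to0$. Products
are compositions of linear maps. The relations are
\begin{align}
 DJ-JD&=J,\label{eq:r1}\\
 Dv&=v,\label{eq:r2}\\
 B^3-B&=3(DB-BD),\label{eq:r3}\\
 s&=Js+v,\label{eq:r4}\\
 wD&=wsw,\label{eq:r5}\\
 u&=(1-B^2)Jut+B^2Ju+Bs,\label{eq:r6}\\
 wu&=0.\label{eq:r7}
\end{align}
A word $b_1,\dots,b_N$ in the letters $-1,0,1$ defines polynomials by
\[
    u_0=0,\qquad u_j=(1-b_j^2)\,t\,u_{j-1}+b_j^2u_{j-1}+b_j .
\]
The letter $0$ multiplies by $t$, and the letter $\pm1$ adds $\pm1$. Every
element of $\ZZ[t]$ is $u_N$ for some word. For each conjugacy class of
algebraic numbers choose an irreducible $g\in\ZZ[t]$ having them as its
roots, and a word with $u_N=g$.

For a root $\theta$ of $g$ let $U_\theta$ have the space $\CC$ at the
vertex $0$ and the space $\CC^N$ at the vertex $1$. In the standard basis,
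with $e_{N+1}=0$, put
\begin{gather*}
 Je_j=e_{j+1},\qquad De_j=je_j,\qquad Be_j=b_je_j,\qquad t=\theta,\\
 v=e_1,\qquad s=\sum_je_j,\qquad w=Ne_N^*,\qquad u=\sum_ju_j(\theta)e_j .
\end{gather*}
Relations \eqref{eq:r1}--\eqref{eq:r5} hold by direct substitution.
Relation \eqref{eq:r6} is the recursion for $u_j$, and
$wu=Ng(\theta)=0$.

\begin{proposition}\label{prop:machine}
Each $U_\theta$ is an isostatic solution. Moreover
$U_\theta^\sigma\simeq U_{\sigma(\theta)}$, and
$\Hom(U_\theta,U_{\theta'})=0$ for $\theta\ne\theta'$.
\end{proposition}
\begin{proof}
The statement on conjugation follows from the formulas. The vector $v$
generates $\CC^N$ under $J$, so a morphism $U_\theta\to U_{\theta'}$ is
determined by its component $\phi_0\in\CC$ at the vertex $0$. Commutation
with $t$ gives $(\theta-\theta')\phi_0=0$. This proves the last statement
and gives $\End(U_\theta)=\CC$. The Euler characteristic of
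\eqref{eq:tangent} is
\[
       (N^2+1)-(3N^2+4N+1)+(2N^2+4N+1)=1 .
\]
It remains to show that $d\mu$ is surjective. Order the variables in the
blocks $(J,D,v)$, $B$, $s$, $w$, $(u,t)$. The relations treated in each
step below involve only that block and earlier ones. It suffices to prove
surjectivity of the diagonal blocks.

\emph{The variables $J,D,v$.}
Take a diagonal variation
$\dot D=\operatorname{diag}(\eta_1,\dots,\eta_N)$. The $(i,j)$ entry of the
derivative of \eqref{eq:r1} is $(i-j-1)\dot J_{ij}$ for $i\ne j+1$, and
$\eta_{j+1}-\eta_j$ for $i=j+1$. The $j$th entry of the derivative of
\eqref{eq:r2} is $(j-1)\dot v_j$ for $j>1$, and $\eta_1$ for $j=1$. These
linear forms are independent.

\emph{The variable $B$.}
The derivative of \eqref{eq:r3} multiplies $\dot B_{ij}$ by
\[
        (b_i^2+b_ib_j+b_j^2-1)-3(i-j).
\]
The parenthesis lies in $\{-1,0,2\}$ and is nonzero for $i=j$. So none of
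these factors vanishes.

\emph{The variables $s$ and $w$.}
The derivative of \eqref{eq:r4} in $s$ is the invertible matrix $1-J$. The
derivative of \eqref{eq:r5} in $w$ is
\[
        \dot w\longmapsto\dot w(D-N)-(\dot ws)w .
\]
If this covector is zero, its values on $e_j$ for $j<N$ give $\dot w_j=0$.
Its value on $e_N$ then gives $\dot w_N=0$. Hence the map is invertible.

\emph{The variables $u,t$.}
The derivative of \eqref{eq:r6} in $u$ is the identity minus a strictly
lower triangular matrix. With the earlier blocks fixed, this relation has
the unique solution $u=\sum_ju_j(t)e_j$ for every $t$. Substitution in
\eqref{eq:r7} leaves $Ng(t)$. Its derivative at $\theta$ is nonzero, since
an irreducible polynomial has simple roots.
\end{proof}

\subsection{The family of spherical objects}
\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Apply Proposition~\ref{prop:encode} to \eqref{eq:r1}--\eqref{eq:r7}. Let
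$a$ be the number of vertices of the resulting graph $\Gamma$ and put
$d_0=a+2$. The graph $\Gamma^\pm$ has $a$ sources and $a$ sinks. Mark a
source which carries a copy of the space at the vertex $0$ of $Q$.

By Lemma~\ref{lem:double} and Proposition~\ref{prop:machine}, the
$X(U_\theta)$ give isostatic configurations of type $\Gamma^\pm$.
Conjugation permutes them as it permutes the numbers $\theta$, and there
are no nonzero morphisms between distinct ones. Their subspaces at the
marked source have dimension one. Put $E_\theta=E(X(U_\theta))$. By
Theorem~\ref{thm:transfer} these are primitive spherical twisted complexes
of primitive Lagrangian spheres, and they satisfy \eqref{eq:family}.
Proposition~\ref{prop:criterion} gives the remaining assertions.
\end{proof}

\section{Eleven points and twelve lines}\label{sec:plane}
For a single field a much smaller graph suffices. Take $V=\CC^3$ and affine
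coordinates $(x,y)$ on $\PP(V)$. Let $H$, $W$ and $T$ be the points at
infinity of the horizontal lines, the vertical lines and the lines of slope
$t$. The other eight points are
\begin{gather*}
 O=(0,0),\quad I=(1,1),\quad A_1=(t,t),\quad A_2=(t^2+1,t^2+1),\\
 B_0=(0,1),\quad B_1=(1,t),\quad B_2=(t,t^2+1),\quad
 B_3=(t^2+1,t^3+t+1).
\end{gather*}
Table~\ref{tab:plane} lists the lines and the incidences. It defines a
bipartite graph with the points as sources and the lines as sinks.

\begin{table}[!htbp]\centering\small
\caption{The configuration for $t^3+t+1$. The incidence of $B_3$ with
$y=0$ is the closing condition. All the others hold identically in $t$.}
\label{tab:plane}
\begin{tabular}{@{}lll@{\qquad}lll@{}}\toprule
Line & Spanned by & Also contains & Line & Spanned by & Also contains\\\midrule
at infinity & $H,W$ & $T$       & $y=tx+1$  & $B_0,T$ & $B_2,B_3$\\
$y=x$       & $O,I$ & $A_1,A_2$ & $y=t$     & $B_1,H$ & $A_1$\\
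$x=0$       & $O,W$ & $B_0$     & $x=t$     & $A_1,W$ & $B_2$\\
$y=1$       & $I,H$ & $B_0$     & $y=t^2+1$ & $B_2,H$ & $A_2$\\
$x=1$       & $I,W$ & $B_1$     & $x=t^2+1$ & $A_2,W$ & $B_3$\\
$y=tx$      & $O,T$ & $B_1$     & $y=0$     & $O,H$   & $B_3$\\
\bottomrule\end{tabular}\end{table}

\begin{proposition}\label{prop:plane}
For each root $\theta$ of $t^3+t+1$, setting $t=\theta$ gives an isostatic
configuration $X_\theta$. One has $X_\theta^\sigma\simeq X_{\sigma(\theta)}$,
and there are no nonzero morphisms $X_\theta\to X_{\theta'}$ for
$\theta\ne\theta'$.
\end{proposition}
\begin{proof}
The points $O,I,H,W$ form a projective frame, so a linear map preserving
these four subspaces is a scalar. A nonzero scalar takes $T$ to $T$ only if
$\theta=\theta'$. This computes all the morphisms. The statement on
conjugation is clear from the coordinates.

Omit the closing incidence and start from the frame. Each line is the span
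of two distinct points. The point $T$ is chosen freely on the line at
infinity. The points $B_0,B_1,A_1,B_2,A_2,B_3$, in this order, are
intersections of two earlier lines with different directions. These are
steps of types (a), (c) and (b) in the proof of
Proposition~\ref{prop:encode}, and they are valid for every $t\in\CC$.
Hence the first $37$ incidences are transverse. Near $X_\theta$ they cut
out $\operatorname{PGL}_3\times\CC$, with coordinate $t$ on the second
factor. The closing incidence is the equation $t^3+t+1=0$, whose roots are
simple. Therefore $H^1C(X_\theta,X_\theta)=H^2C(X_\theta,X_\theta)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Here $a=11$ and $b=12$, so Theorem~\ref{thm:transfer} applies in
multiplicity at least $14$. Every source carries a subspace of dimension
one. By Proposition~\ref{prop:plane} the three objects $E(X_\theta)$
satisfy the hypotheses of Proposition~\ref{prop:criterion}. The polynomial
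$t^3+t+1$ is irreducible of discriminant $-31$, so its Galois group is
$\mathfrak S_3$ and $\QQ(\theta)$ is not abelian over $\QQ$.
Proposition~\ref{prop:criterion} completes the proof.
\end{proof}

\subsection*{AI use declaration}
This paper, including its proofs, was written by an AI system.

\end{document}
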